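# A uniform Improved New Intersection Theorem and the Loewy Length Conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Improved New Intersection Theorem says that a local ring carrying a suitable free complex of length $s$ has $s$ elements generating an ideal of finite colength. We bound this colength, in every characteristic, in terms of $s$ and the lengths that occur in the hypothesis. The bound is independent of the ring, its embedding dimension and the ranks of the complex. For resolutions of modules it is also independent of $s$. We prove an analogous theorem for Loewy lengths, with a bound that depends on the embedding dimension, and show that this dependence is necessary. The examples disprove the Loewy Length Conjecture over every field, with an unbounded gap.

## 1. Introduction

Throughout, $(R,\mathfrak m,k)$ is a commutative Noetherian local ring. We write $\lambda$ for length, $e(R)$ for multiplicity and $\operatorname{edim}R$ for embedding dimension. The *generalized Loewy length* $\operatorname{gll}(R)$ is the least $N$ such that $\mathfrak m^N$ lies in an ideal generated by a system of parameters.

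### Previous results

Let $F=(0\to F_s\to\cdots\to F_0\to0)$ be a complex of finite free $R$-modules. Suppose that
$$\lambda(H_i(F))\le l\ \text{ for all } i>0,\qquad \lambda(Rz)\le l\ \text{ for some } z\in H_0(F)\setminus\mathfrak mH_0(F).\tag{$*_l$}$$

Schoutens's Asymptotic Improved New Intersection Theorem [Sch, §13] concerns rings of mixed characteristic with $\operatorname{edim}R\le m$ and complexes with $\operatorname{rank}F_i\le r$. It gives $\dim R\le s$ provided the residue characteristic or the ramification index is at least a number $\kappa(m,r,l)$.

André's construction of big Cohen–Macaulay algebras [An] removed the proviso. Three refinements followed.

- Avramov, Iyengar and Neeman [AIN] gave a version for an arbitrary ideal $I$, with the level of $F$ in place of its length.
- Christensen and Ferraro [CF] proved $s\ge\dim R-\dim R/I$ when $z$ and the higher homology are $I$-power torsion.
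- Kekkou [Ke] proved $\operatorname{level}F\ge\dim R-\dim R/I+1$ under the same hypothesis.

These results bound the dimension and make no use of the size of $l$. Quantitative results are known for a nonzero module $M$ of finite length and finite projective dimension over special rings.

- Iyengar, Ma and Walker [IMW] conjectured that $e(R)\le\lambda(M)$ and proved it for strict complete intersections. The bound on Dutta multiplicity from the recent proof of Lech's conjecture gives it for all complete intersections; see [KC, §1.4] and the references there.
- The *Loewy Length Conjecture* of Corso, Huneke, Polini and Ulrich asserts that $\mathfrak m^lM=0$ implies $\operatorname{gll}(R)\le l$. KC and Pollitz [KP], extending [ABIM], proved it when $\operatorname{gr}_{\mathfrak m}R$ is Cohen–Macaulay and $k$ is infinite. Asgharzadeh [As, §6] showed that it can fail by one when $k$ is finite.

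I know of no earlier bound for $e(R)$ in terms of $\lambda(M)$ that is valid for all rings. Nor do I know of an earlier counterexample to the Loewy Length Conjecture with infinite residue field.

### New results

**Theorem A.** *For all $s\ge0$ and $l\ge1$ there is an integer $B(s,l)$ with the following property. Let $R$ be any Noetherian local ring, and let $F$ be a complex of flat $R$-modules in degrees $0,\dots,s$ satisfying $(*_l)$. Then there are $x_1,\dots,x_s\in\mathfrak m$ with*
$$\lambda\big(R/(x_1,\dots,x_s)\big)\le B(s,l).$$
*In particular $\dim R\le s$, and if $\dim R=s$ then $e(R)\le B(s,l)$.*

The conclusion $\dim R\le s$ says only that this colength can be made finite. Inserting André's theorem into Schoutens's argument would give a bound depending on $(m,r,l)$. Theorem A needs neither $m$ nor $r$.

If the embedding dimension is bounded, then the homology need not have finite length. It is enough to bound its Loewy length.

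**Theorem B.** *For all $n,l\ge1$ there is an integer $N(n,l)\ge1$ with the following property. Let $\operatorname{edim}R\le n$, and let $F$ be a complex of flat $R$-modules in degrees $0,\dots,s$. Suppose that $\mathfrak m^l$ annihilates $H_i(F)$ for all $i>0$ and annihilates some $z\in H_0(F)\setminus\mathfrak mH_0(F)$. Then*
$$\mathfrak m^{N(n,l)}\subseteq(x_1,\dots,x_s)\quad\text{for some }x_1,\dots,x_s\in\mathfrak m .$$

Theorem 4.2 extends this to levels and arbitrary ideals, and so gives a uniform version of the inequalities of [CF] and [Ke]. Corollary 4.3 deduces a weak form of the Loewy Length Conjecture for all local rings.

For modules, the dimension also drops out of Theorem A.

**Theorem C.** *For each $l\ge1$ there is an integer $C(l)$ with the following property. Suppose that $R$ has a finitely generated module $M$ of finite projective dimension with a minimal generator $z$ such that $\lambda(Rz)\le l$. Then $R$ has a system of parameters of colength at most $C(l)$. In particular, $e(R)\le C(\lambda(M))$ for every nonzero module $M$ of finite length and finite projective dimension.*

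In contrast, $n$ cannot be removed from Theorem B, even for modules over rings of dimension one.

**Theorem D.** *Let $k$ be any field and let $d,b\ge1$. Each of the following occurs for some $d$-dimensional Cohen–Macaulay local $k$-algebra $R$ with residue field $k$ and $\operatorname{gll}(R)\ge b$.*

1. *$R$ is reduced and has a finitely generated module $M\ne0$ of finite projective dimension with $\mathfrak m^3M=0$.*
2. *$R$ is Gorenstein and has such a module with $\mathfrak m^4M=0$.*
3. *There is a finite flat local extension $(S,\mathfrak n,k)$ of $R$ with $\mathfrak n^{14}=(\mathbf y)\mathfrak n^{13}$ for some system of parameters $\mathbf y$ of $S$.*

Part (1) disproves the Loewy Length Conjecture over every field. The rings in (2) have Auslander index at most $4$, by [ABIM, Lemma 1.3]. So the gap in Ding's conjecture $\operatorname{index}R=\operatorname{gll}(R)$ is unbounded; De Stefani [DS] gave examples with values $5$ and $6$.

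In (3), $S$ is Cohen–Macaulay and $\operatorname{gll}(S)\le14$. This disproves the conjecture $\operatorname{gll}(R)\le\operatorname{gll}(S)$ of [KP, §3]. For infinite $k$, the reduction numbers satisfy $r(\mathfrak n)\le13$ and $r(\mathfrak m)\ge b-1$. Thus Hanes's conjecture $r(\mathfrak m)\le r(\mathfrak n)$, as quoted in [KP, §3], also fails with an unbounded gap.

The bounds $B$, $N$ and $C$ are not effective, and the proofs use André's theorem. The device of completing an ultraproduct is from [Sch]. Lemma 2.1 is a form of the ghost lemma, used in the manner of [AIN].

## 2. Essential sequences

A complex $P$ of $R$-modules *has $c$ layers* if there are subcomplexes
$$0=P^0\subseteq P^1\subseteq\cdots\subseteq P^c=P$$
such that each $P^j/P^{j-1}$ is a complex of flat modules with zero differential. Zero quotients are allowed, so a complex with $c$ layers also has $c+1$ layers. The property is preserved by base change. A complex of flat modules in degrees $0,\dots,s$ has $s+1$ layers.

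A cycle in $P_0$ is *visible* if it does not lie in $\mathfrak mP_0+\partial P_1$. Equivalently, it has nonzero class in $H_0(P\otimes k)$.

For $\mathbf y=y_1,\dots,y_D$ in $\mathfrak m$, let $K(\mathbf y)$ be the Koszul complex, with its standard basis $e_J$ for $J\subseteq\{1,\dots,D\}$, where $e_\emptyset=1$. Write $\mathbf y^T=y_1^T,\dots,y_D^T$.

**Definition.** The sequence $y_1,\dots,y_D$ is *essential* if there is no chain map $\varphi\colon K(\mathbf y)\to P$ such that $P$ has $D$ layers and $\varphi(1)$ is visible.

The empty sequence is essential. By base change, a sequence that is not essential in $R$ is not essential in any nonzero quotient of $R$.

**Lemma 2.1.** *Let $W$ be an $R$-module with $W\ne\mathfrak mW$. Suppose that for each $i=1,\dots,D$ there is an exact sequence*
$$0\to W\xrightarrow{\alpha_i}W_i\xrightarrow{\beta_i}W\to0$$
*such that $y_i$ acts on $W_i$ as $\alpha_i\beta_i$, and $y_jW_i=0$ for $j\ne i$. Then $\mathbf y$ is essential.*

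*Proof.* For a complex $C$ of flat modules, the $i$th sequence gives a connecting map $\delta_i\colon H_*(C\otimes W)\to H_{*-1}(C\otimes W)$. It is natural in $C$, and it is zero if $C$ has zero differential.

Let $P$ have $D$ layers, and let $E^j$ be the image of $H(P^j\otimes W)$ in $H(P\otimes W)$. By flatness the sequence
$$H(P^{j-1}\otimes W)\to H(P^j\otimes W)\to H\big((P^j/P^{j-1})\otimes W\big)$$
is exact, and $\delta_i$ vanishes on its last term. Hence $\delta_iE^j\subseteq E^{j-1}$. It follows that $\delta_1\cdots\delta_D=0$ on $H(P\otimes W)$.

The hypotheses give $(\mathbf y)W=0$, so $K(\mathbf y)\otimes W$ has zero differential. If $i\in J$ and $\beta_i(\tilde w)=w$, then
$$\partial(e_J\otimes\tilde w)=\pm e_{J\setminus i}\otimes y_i\tilde w=\pm e_{J\setminus i}\otimes\alpha_i(w).$$
Thus $\delta_i(e_J\otimes w)=\pm e_{J\setminus i}\otimes w$, and so $\delta_1\cdots\delta_D(e_{\{1,\dots,D\}}\otimes w)=\pm1\otimes w$.

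By naturality, $\varphi(1)\otimes w$ is a boundary in $P\otimes W$ for every chain map $\varphi\colon K(\mathbf y)\to P$ and every $w\in W$. Choose $w\notin\mathfrak mW$ and an $R$-linear map $W\to k$ sending $w$ to $1$. Applying this map shows that $\varphi(1)$ is not visible. ∎

We use the following theorem of Hochster and André ([Ho], [An], together with [BH, Corollary 8.5.3]). Every Noetherian local ring $(S,\mathfrak n)$ has a module $\mathcal B$ with $\mathcal B\ne\mathfrak n\mathcal B$ on which every system of parameters is a regular sequence.

**Lemma 2.2.**

(a) *A sequence in $\mathfrak m$ that is linearly independent modulo $\mathfrak m^2$ is essential.*

(b) *Let $y_1,\dots,y_D$ be a system of parameters of a Noetherian local ring $S$, and let $\mathfrak a\subseteq(y_1^2,\dots,y_D^2)$ be an ideal. Then the image of $\mathbf y$ in $S/\mathfrak a$ is essential.*

*Proof.* We apply Lemma 2.1. In both cases $\alpha_i$ is multiplication by $y_i$ and $\beta_i$ is the projection.

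(a) Choose an $R$-linear map $\mathfrak m\to k$ that sends $y_i$ to $1$ and the other $y_j$ to $0$. Let $\mathfrak a_i$ be its kernel. Take $W=k$ and $W_i=R/\mathfrak a_i$.

(b) Take $W=\mathcal B/(\mathbf y)\mathcal B$ and $W_i=\mathcal B/(y_1,\dots,y_i^2,\dots,y_D)\mathcal B$. These are $S/\mathfrak a$-modules. The map $\alpha_i$ is injective because $y_i$ is a nonzerodivisor on $\mathcal B/(y_j:j\ne i)\mathcal B$. ∎

The next lemma is a standard comparison of Koszul complexes, familiar from work on the canonical element conjecture.

**Lemma 2.3.** *Let $X$ be a complex with $\mathfrak m^lH_i(X)=0$ for all $i\ge0$, and let $\zeta\in X_0$ be a cycle. For any $x_1,\dots,x_D\in\mathfrak m$ and any $T\ge Dl$, there is a chain map $K(\mathbf x^T)\to X$ sending $1$ to $\zeta$.*

*Proof.* Put $x_J=\prod_{i\in J}x_i$. The rule $e_J\mapsto x_J^q\,e_J$ defines a chain map $K(\mathbf x^{t+q})\to K(\mathbf x^t)$ that fixes $1$.

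We construct chain maps $\varphi_j\colon K(\mathbf x^{jl})_{\le j}\to X$ with $\varphi_j(1)=\zeta$, by induction on $j$. The case $j=0$ is clear. Given $\varphi_j$, define $\varphi_{j+1}$ in degrees at most $j$ by composing $\varphi_j$ with $K(\mathbf x^{(j+1)l})\to K(\mathbf x^{jl})$.

For $|J|=j+1$ we then have $\varphi_{j+1}(\partial e_J)=x_J^l\,\varphi_j(\partial e_J)$. Since $\varphi_j(\partial e_J)$ is a cycle and $x_J^l\in\mathfrak m^l$, this element is a boundary. Define $\varphi_{j+1}(e_J)$ to be a preimage of it.

Finally, compose $\varphi_D$ with $K(\mathbf x^T)\to K(\mathbf x^{Dl})$. ∎

## 3. Essential sequences of bounded colength

**Proposition 3.1.** *For all $n,T\ge1$ there is an integer $\nu=\nu(n,T)\ge1$ with the following property. Every local ring $R$ with $\operatorname{edim}R\le n$ has elements $x_1,\dots,x_D\in\mathfrak m$, for some $D\le n$, such that $\mathfrak m^\nu\subseteq(\mathbf x)$ and $\mathbf x^T$ is essential.*

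The number $D$ may exceed $\dim R$.

*Proof.* Suppose not. For each $w\ge1$ choose a ring $(R_w,\mathfrak m_w)$ of embedding dimension at most $n$ for which the assertion fails with $\nu=w$. Fix a nonprincipal ultrafilter on the positive integers; "almost all" refers to this ultrafilter.

*Step 1: a Noetherian limit ring.* The ultraproduct $(R_\natural,\mathfrak m_\natural)$ of the $R_w$ is a local ring, not necessarily Noetherian, whose maximal ideal has $n$ generators. For each $L$, the ring $R_\natural/\mathfrak m_\natural^L$ is the ultraproduct of the rings $R_w/\mathfrak m_w^L$. Because $\mathfrak m_\natural$ is finitely generated, the completion $(S,\mathfrak n)$ of $R_\natural$ is a Noetherian local ring with
$$\mathfrak n=\mathfrak m_\natural S,\qquad S/\mathfrak n^L=R_\natural/\mathfrak m_\natural^L\quad\text{for all }L;$$
see [Sch, Theorem 2.2 and its proof]. Put $D=\dim S\le n$.

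Take a system of parameters of $S$ and an integer $a\ge1$ such that the ideal it generates contains $\mathfrak n^a$. Approximating the parameters modulo $\mathfrak n^{a+1}$ gives $x_1,\dots,x_D\in\mathfrak m_\natural$ with
$$\mathfrak m_\natural^a\subseteq(\mathbf x)+\mathfrak m_\natural^{a+1}.$$
By Nakayama's lemma, $\mathbf x$ is a system of parameters of $S$.

Represent $\mathbf x$ by sequences $\mathbf x_w$ in $\mathfrak m_w$. By Łoś's theorem and Nakayama's lemma, $\mathfrak m_w^a\subseteq(\mathbf x_w)$ for almost all $w$. Almost all $w$ are at least $a$. So, by the choice of $R_w$, the sequence $\mathbf y_w=\mathbf x_w^T$ is not essential for almost all $w$.

*Step 2: truncation.* Put $\mathbf y=\mathbf x^T$ and choose $L\ge1$ with $\mathfrak n^L\subseteq(y_1^2,\dots,y_D^2)S$. Let $A_w=R_w/\mathfrak m_w^L$. The ultraproduct of the $A_w$ is the Artinian ring $A=S/\mathfrak n^L$.

For almost all $w$, the sequence $\mathbf y_w$ is not essential in $A_w$. So there are an $A_w$-complex $P_w$ with $D$ layers and a chain map $\varphi_w\colon K(\mathbf y_w;A_w)\to P_w$ with $\varphi_w(1)$ visible.

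*Step 3: an ultraproduct $E$ of flat $A_w$-modules $E_w$ is flat over $A$.* This step removes the ranks from the bound. Given a map $A^r\to A$, extend it to an exact sequence $A^q\to A^r\to A$. This is possible because $A$ is Noetherian.

Represent the two matrices over the $A_w$. By Łoś's theorem, $A_w^q\to A_w^r\to A_w$ is exact for almost all $w$. By flatness, so is $E_w^q\to E_w^r\to E_w$. Hence $E^q\to E^r\to E$ is exact. This verifies the equational criterion for flatness.

*Step 4: the contradiction.* Take the degreewise ultraproducts of the $P_w$, of their filtrations and of the $\varphi_w$. Ultraproducts preserve exact sequences. So by Step 3 we obtain an $A$-complex $P$ with $D$ layers and a chain map $\varphi\colon K(\mathbf y;A)\to P$.

If $\varphi(1)$ lay in $\mathfrak nP_0+\partial P_1$, then $\varphi_w(1)$ would lie in $\mathfrak m_w(P_w)_0+\partial(P_w)_1$ for almost all $w$, which is false. So $\varphi(1)$ is visible, and $\mathbf y$ is not essential in $A$. This contradicts Lemma 2.2(b). ∎

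## 4. The uniform intersection theorems

Set $N(n,l)=\nu(n,nl)$.

**Theorem 4.1.** *Let $\operatorname{edim}R\le n$, and let $X\to P$ be a chain map that sends some cycle $\zeta\in X_0$ to a visible cycle. Suppose that $P$ has $s+1$ layers and that $\mathfrak m^lH_i(X)=0$ for all $i\ge0$. Then $\mathfrak m^{N(n,l)}\subseteq(x_1,\dots,x_s)$ for some $x_1,\dots,x_s\in\mathfrak m$.*

*Proof.* Take $x_1,\dots,x_D$ from Proposition 3.1 with $T=nl$. Since $T\ge Dl$, Lemma 2.3 gives a chain map $K(\mathbf x^T)\to X\to P$ sending $1$ to a visible cycle. As $\mathbf x^T$ is essential, $P$ does not have $D$ layers. Hence $D\le s$. Put $x_i=0$ for $D<i\le s$. ∎

Let $F$ be a complex in nonnegative degrees, and let $\zeta\in F_0$ represent $z\in H_0(F)\setminus\mathfrak mH_0(F)$. Then $\zeta$ is visible. As in [AIN], define a subcomplex $X=X(F,\zeta)$ of $F$ by
$$X_0=R\zeta+\partial F_1,\qquad X_i=F_i\quad(i>0).$$
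It satisfies $H_0(X)=Rz$ and $H_i(X)=H_i(F)$ for $i>0$.

**Proof of Theorem B.** Apply Theorem 4.1 to the inclusion $X(F,\zeta)\to F$. ∎

### Levels and arbitrary ideals

A bounded complex $F$ of finite free modules has *level* at most $c$ if it is a homotopy retract of a complex with $c$ layers, the layers consisting of finite free modules [AIN, §2].

**Theorem 4.2.** *Let $\operatorname{edim}R\le n$. Let $F$ be either a complex of flat modules in degrees $0,\dots,s$, or a bounded complex of finite free modules in nonnegative degrees of level at most $s+1$. Let $I$ be an ideal that annihilates $H_i(F)$ for all $i>0$ and annihilates some $z\in H_0(F)\setminus\mathfrak mH_0(F)$. If $\mathfrak m^l\subseteq I+(u_1,\dots,u_t)$ with $u_i\in\mathfrak m$, then*
$$\mathfrak m^{N(n,nl)}\subseteq(x_1,\dots,x_{s+t})\quad\text{for some }x_1,\dots,x_{s+t}\in\mathfrak m.$$

Taking for $\mathbf u$ a system of parameters of $R/I$ recovers $\dim R\le s+\dim R/I$.

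*Proof.* If $t\ge n$, choose the $x_i$ to generate $\mathfrak m$. So assume $t<n$.

Let $X=X(F,\zeta)$. In both cases there is a chain map $X\to P$ to a complex with $s+1$ layers that sends $\zeta$ to a visible cycle. Let $K=K(\mathbf u)$. We check the hypotheses of Theorem 4.1 for $X\otimes K\to P\otimes K$.

The subcomplexes $\bigoplus_iP^{j-i}\otimes K_i$ show that $P\otimes K$ has $s+t+1$ layers. Here $P^j=0$ for $j\le0$ and $P^j=P$ for $j>s$.

The image of $\zeta\otimes1$ is visible, because $K\otimes k$ has zero differential.

The homology of $X\otimes K$ is annihilated by $(\mathbf u)$. It is also annihilated by $I^{t+1}$, because $X\otimes K$ has a filtration with $t+1$ quotients, each a direct sum of shifts of $X$. Since $\mathfrak m^{nl}\subseteq I^{t+1}+(\mathbf u)$, Theorem 4.1 applies with $nl$ in place of $l$. ∎

**Corollary 4.3.** *Let $\operatorname{edim}R\le n$.*

1. *If $M\ne0$ is any $R$-module of finite flat dimension with $\mathfrak m^lM=0$, then $\operatorname{gll}(R)\le N(n,l)$.*
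2. *If $R\to S$ is a local homomorphism of finite flat dimension and $S$ is Cohen–Macaulay, then $\operatorname{gll}(R)\le N(n,\operatorname{gll}(S))$.*

*Proof.* (1) A finite flat dimension over $R$ is at most $d=\dim R$, by [AB]. Also $M\ne\mathfrak mM$, since $\mathfrak m^lM=0$. Apply Theorem B to a flat resolution of $M$ in degrees $0,\dots,d$. The resulting $d$ elements form a system of parameters.

(2) Apply (1) to $S/(\mathbf y)$, where $\mathbf y$ is a system of parameters realizing $\operatorname{gll}(S)$. ∎

### Removing the embedding dimension

**Proposition 4.4.** *Let $F$ and $z$ be as in Theorem A. Put $h_0=\lambda(Rz)$ and $h_i=\lambda(H_i(F))$ for $i>0$. Then*
$$\operatorname{edim}R\le s-1+\sum_{i=0}^s\binom si h_i .$$

*Proof.* Let $X=X(F,\zeta)$. Consider sequences $y_1,\dots,y_j$ in $\mathfrak m$ that are linearly independent modulo $\mathfrak m^2$ and admit a chain map $\varphi\colon K(\mathbf y)\to X$ with $\varphi(1)=\zeta$. The empty sequence qualifies. Choose $\mathbf y$ and $\varphi$ with $j$ maximal. By Lemma 2.2(a), $\mathbf y$ is essential. Since $F$ has $s+1$ layers, $j\le s$.

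The module of homotopy classes of chain maps $K(\mathbf y)\to X$ is $H_0(\operatorname{Hom}(K(\mathbf y),X))$. Filtering $K(\mathbf y)$ by degree shows that its length is at most $\sum_i\binom jih_i$. So the annihilator $\mathfrak b$ of the class of $\varphi$ has colength at most $\sum_i\binom sih_i$.

The ideal $\mathfrak b$ is proper, since $z\ne0$. If $y'\in\mathfrak b$, then $y'\varphi$ is null-homotopic. Hence $\varphi$ extends to the mapping cone of multiplication by $y'$ on $K(\mathbf y)$, which is $K(\mathbf y,y')$. Maximality of $j$ forces $y'\in(\mathbf y)+\mathfrak m^2$. Therefore
$$\sum_i\binom sih_i\ \ge\ \lambda(R/\mathfrak b)\ \ge\ \lambda\big(R/((\mathbf y)+\mathfrak m^2)\big)\ =\ 1+\operatorname{edim}R-j\ \ge\ 1+\operatorname{edim}R-s .\qquad∎$$

**Proof of Theorem A.** By Proposition 4.4, $\operatorname{edim}R\le n$, where $n=s+2^sl$. A module of length at most $l$ is annihilated by $\mathfrak m^l$. So Theorem B gives $x_1,\dots,x_s\in\mathfrak m$ with $\mathfrak m^N\subseteq(\mathbf x)$, where $N=N(n,l)$. Then
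$$\lambda(R/(\mathbf x))\le\lambda(R/\mathfrak m^N)\le\binom{n+N-1}{n}=:B(s,l).$$
Krull's height theorem gives $\dim R\le s$. If equality holds, then $\mathbf x$ is a system of parameters, and so $e(R)\le\lambda(R/(\mathbf x))$. ∎

### Removing the dimension

**Proof of Theorem C.** Put $C(l)=\max_{0\le s\le l}B(s,l)$. We induct on $d=\dim R$.

Theorem A and the Auslander–Buchsbaum formula give $d\le\operatorname{pd}M\le\operatorname{depth}R$. So $R$ is Cohen–Macaulay and $\operatorname{pd}M=d$. Let $I=\operatorname{ann}z$. This is an $\mathfrak m$-primary ideal of colength at most $l$.

If $d\le l$, apply Theorem A to the minimal free resolution of $M$.

Suppose $d>l$. Then $\lambda(R/\mathfrak m^2)>l$, so $I\not\subseteq\mathfrak m^2$. By prime avoidance there is a nonzerodivisor $x\in I\setminus\mathfrak m^2$. Take a minimal free cover $F_0\to M$ that sends a basis element $\zeta$ to $z$, and let $L\subseteq\mathfrak mF_0$ be its kernel. Since $x$ is regular on $R$ and on $L$, the module $M'=L/xL$ has finite projective dimension over $R/xR$.

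The element $x\zeta$ lies in $L$. It does not lie in $\mathfrak m^2F_0$, which contains $\mathfrak mL$. So its class $z'$ is a minimal generator of $M'$. Moreover $Iz'=0$, because $I\zeta\subseteq L$ gives $Ix\zeta\subseteq xL$.

By induction, $R/xR$ has a system of parameters of colength at most $C(l)$. Lift it to $R$ and adjoin $x$. ∎

## 5. The embedding dimension is necessary in Theorem B

The examples come from a graded domain that has no units of small positive degree. We choose a positively graded subring and specialize it to a curve without changing it in low degrees.

**Lemma 5.1.** *Let $a,c\ge1$ and $l\ge2$. Let $G$ be a finitely generated $\mathbb Z$-graded $k$-algebra that is a domain, and suppose that the degree of every homogeneous unit of $G$ is divisible by $a$. Let $V$ and $U$ be finite sets of nonzero homogeneous elements such that:*

- *$V$ generates the unit ideal, and its elements have degrees between $1$ and $c$;*
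- *the elements of $U$ have degree at least $2-l$.*

*Then there are a one-dimensional reduced local $k$-algebra $(R,\mathfrak m,k)$, essentially of finite type, a ring $Q\supseteq R$, and a $k$-algebra map $\pi\colon G\to Q$ such that*
$$\pi(V)\subseteq\mathfrak m,\qquad\mathfrak m^l\,\pi(U)\subseteq\mathfrak m,\qquad\operatorname{gll}(R)\ge a/c .$$

*Proof.* *The subring.* Let $\mathfrak g\subseteq G$ be the $k$-span of all products
$$v_1\cdots v_i\,u_1\cdots u_j\qquad(v_h\in V,\ u_h\in U,\ j\ge0,\ i\ge(l-1)j+1).$$
Then $V\subseteq\mathfrak g$, and $\mathfrak g$ is closed under multiplication. A product of $l$ of these spanning elements has $i\ge(l-1)j+l=(l-1)(j+1)+1$. Hence $\mathfrak g^lU\subseteq\mathfrak g$.

The displayed product has degree at least $i+(2-l)j\ge j+1$. So a bound on its degree bounds $j$, and then bounds $i$. Thus $\Gamma=k\oplus\mathfrak g$ is a nonnegatively graded subring of $G$ with $\Gamma_0=k$ and finite-dimensional graded pieces.

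*The specialization.* The maximal ideals of $G$ have zero intersection, and $\Gamma_{<a}$ is finite-dimensional. So there are maximal ideals $\mathfrak p_1,\dots,\mathfrak p_r$ of $G$ with $\Gamma_{<a}\cap\mathfrak p_1\cap\cdots\cap\mathfrak p_r=0$. Their residue fields $\kappa_h$ are finite over $k$. Put $Q=\prod_h\kappa_h((t))$, and define a ring map $\pi\colon G\to Q$ on homogeneous elements by
$$\pi(g)=\big((g\bmod\mathfrak p_h)\,t^{\deg g}\big)_h .$$
Then $R'=\pi(\Gamma)$ is a graded subring of $\prod_h\kappa_h[t]$, and $\Gamma\to R'$ is bijective in degrees less than $a$.

Each $\mathfrak p_h$ misses some element of $V$, so $\prod_h\kappa_h[t]$ is a finite module over $k[\pi(V)]$. Hence $R'$ is a reduced finitely generated $k$-algebra of dimension one. Let $R$ be its localization at the irrelevant ideal $\pi(\mathfrak g)$. Then $\dim R=1$. The elements of $R'$ outside $\pi(\mathfrak g)$ are units in $Q$, so $R\subseteq Q$. The two required inclusions follow from $V\subseteq\mathfrak g$ and $\mathfrak g^lU\subseteq\mathfrak g$.

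*The lower bound.* Suppose that $\mathfrak m^N\subseteq yR$ with $y\in\mathfrak m$ and $cN<a$. The ring $R$ surjects onto $R'/R'_{\ge a}\cong\Gamma/\Gamma_{\ge a}$. Let $\tilde y\in\mathfrak g$ represent the image of $y$. For each $v\in V$ there is $r_v\in\Gamma$ with
$$v^N\equiv\tilde y\,r_v\pmod{\Gamma_{\ge a}} .$$
The element $v^N$ is nonzero and homogeneous of degree at most $cN<a$. So it is the form of lowest degree in $\tilde yr_v$. As $G$ is a domain, $v^N$ is the product of the lowest forms of $\tilde y$ and $r_v$.

Consequently the lowest form $g$ of $\tilde y$ satisfies $1\le\deg g<a$ and divides $v^N$ for every $v\in V$. These powers generate the unit ideal of $G$, so $g$ is a unit. This contradicts the hypothesis on the degrees of units. ∎

The next lemma passes to higher dimension.

**Lemma 5.2.** *Let $R$ be Cohen–Macaulay of dimension one, and let $R_d=R[[t_1,\dots,t_{d-1}]]$. Then $\operatorname{gll}(R)\le\operatorname{gll}(R_d)^d$.*

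*Proof.* Let $\mathbf y$ be a system of parameters realizing $N=\operatorname{gll}(R_d)$, and put $E=R_d/(\mathbf y)$. The Koszul complex on $\mathbf y$ is a finite flat resolution of $E$ over $R$. Since $E$ has finite length over $R$, it has a minimal free resolution $0\to R^\mu\to R^\mu\to E\to0$. Here $\mu=\dim_kE/\mathfrak mE\le N^{d-1}$.

Let $\Delta\in\mathfrak m$ be the determinant of the presenting matrix. By Fitting's lemma,
$$\mathfrak m^{N\mu}\subseteq(\operatorname{ann}E)^\mu\subseteq\operatorname{Fitt}_0(E)=\Delta R.$$
Hence $\operatorname{gll}(R)\le N\mu\le N^d$. ∎

**Proof of Theorem D.** It suffices to treat $d=1$, with $b$ arbitrary. For larger $d$, adjoin $d-1$ power series variables to $R$ and $S$, let them act as zero on $M$, append them to $\mathbf y$, and apply Lemma 5.2.

**(1)** Let $Z$ be an $a\times a$ matrix of indeterminates of degree $1$, and let $G=k[Z,1/\det Z]$. Since $\det Z$ is irreducible, the units of $G$ are the nonzero scalar multiples of the powers of $\det Z$. Their degrees are divisible by $a$.

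Let $V$ be the set of entries of $Z$. Let $U$ be the set of entries of $Z^{-1}$; these have degree $-1$. Lemma 5.1, with $c=1$ and $l=3$, gives a reduced one-dimensional ring $R$ with $\operatorname{gll}(R)\ge a$. Such a ring is Cohen–Macaulay.

The matrix $\Phi=\pi(Z)$ has entries in $\mathfrak m$ and is invertible over $Q$. So there is an exact sequence
$$0\to R^a\xrightarrow{\ \Phi\ }R^a\to M\to0$$
with $M\ne0$. For $q\in\mathfrak m^3$ the matrix $q\Phi^{-1}$ has entries in $R$, so $qR^a\subseteq\Phi R^a$. Thus $\mathfrak m^3M=0$. Take $a\ge b$.

**(2)** Take $R$ and $\Phi$ from (1), and let $\omega$ be a canonical module of $R$. The trivial extension $\widetilde R=R\ltimes\omega$ is Gorenstein of dimension one [BH, proof of Theorem 3.3.6]. It surjects onto $R$, so $\operatorname{gll}(\widetilde R)\ge\operatorname{gll}(R)$.

The element $\det\Phi$ is regular on $\widetilde R$. Hence $M\otimes_R\widetilde R$ is a nonzero $\widetilde R$-module of projective dimension one. It is annihilated by $\mathfrak m^3\widetilde R$, which contains the fourth power $\mathfrak m^4\oplus\mathfrak m^3\omega$ of the maximal ideal.

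**(3)** Let $a\ge6b$ be odd. Put $\epsilon_0=0$, $\epsilon_i=2$ for $1\le i\le a-3$, and $\epsilon_{a-2}=\epsilon_{a-1}=3$. Then $\sum_i\epsilon_i=2a$.

Let $J=\{1,\dots,a-1\}\setminus\{2\}$. Let $Z=(Z_{ij})$, for $2\le i\le a-1$ and $j\in J$, be a square matrix of indeterminates with $\deg Z_{ij}=\epsilon_i-j$. Let $f$ be a further indeterminate, of degree $a$, and put
$$G=k[f,\,f^{-1},\,Z,\,1/\det Z].$$
The degree of $\det Z$ is $2a-a(a-1)/2$, which is divisible by $a$ because $a$ is odd. The units of $G$ are the nonzero scalar multiples of the elements $f^\alpha(\det Z)^\beta$ with $\alpha,\beta\in\mathbb Z$. So all their degrees are divisible by $a$.

Let $G'=G[w]/(w^a-f)$, with $\deg w=1$. It is free over $G$ on the basis
$$e_0=1,\qquad e_1=w^2,\qquad e_i=\sum_{j\in J}Z_{ij}w^j\quad(2\le i\le a-1),$$
and $e_i$ is homogeneous of degree $\epsilon_i$. The element $e_1$ is a unit. Write
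$$e_ie_j=\sum_h v_{ij}^h\,e_h\quad(i,j\ge1),\qquad e_1^{-1}=\sum_hu_he_h .$$
Let $V$ be the set of nonzero $v_{ij}^h$, and let $U$ be the set of nonzero $u_h$.

The degrees $\epsilon_i+\epsilon_j-\epsilon_h$ of the elements of $V$ lie between $1$ and $6$. The degrees $-2-\epsilon_h$ of the elements of $U$ are at least $-5$. In $G'/VG'$ the unit $e_1$ has square zero, so $G'/VG'=0$. Since $G'$ is free over $G$, the set $V$ generates the unit ideal of $G$. Lemma 5.1, with $c=6$ and $l=7$, now gives $R$, $Q$ and $\pi$ with $\operatorname{gll}(R)\ge a/6\ge b$.

Let $S_1=\bigoplus_iRe_i\subseteq Q\otimes_GG'$. Since $\pi(V)\subseteq\mathfrak m$, this is a subring. It is free of rank $a$ over $R$, and $e_ie_j\in\mathfrak mS_1$ for $i,j\ge1$. So $S_1$ is local with residue field $k$, and its maximal ideal satisfies $\mathfrak n_1^2\subseteq\mathfrak mS_1$.

From $\mathfrak m^7\pi(U)\subseteq R$ we get $\mathfrak m^7e_1^{-1}\subseteq S_1$. Therefore $\mathfrak n_1^{14}\subseteq\mathfrak m^7S_1\subseteq e_1S_1$.

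Finally, let $S=S_1[y]/(y^{14}-e_1)$. This ring is finite and free over $R$, hence Cohen–Macaulay of dimension one. It is local with maximal ideal $\mathfrak n=\mathfrak n_1S+yS$ and residue field $k$. Since $\mathfrak n_1^{14}S\subseteq y^{14}S$, we obtain
$$\mathfrak n^{14}=\mathfrak n_1^{14}S+y\,\mathfrak n^{13}=y\,\mathfrak n^{13}.\qquad∎$$
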